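# Many projectively unique polytopes: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adiprasito and Ziegler constructed infinitely many 4-polytopes whose realization spaces have dimension at most 96, and infinitely many projectively unique polytopes of dimension 69. We give short, elementary proofs of both theorems, with 96 lowered to 30 and 69 lowered to 7. The first family consists of points on two hyperbolas together with four further vertices. The second is built from two regular polygons and two tetrahedra. We also recover their results on inscribed polytopes and on number fields, the latter in a dimension independent of the field.

## 1. Introduction

A *realization* of a $d$-polytope $P$ with $N$ labelled vertices is a polytope in $\mathbb R^d$ with the same labelled face lattice. The realizations form a semialgebraic set $\mathcal R(P)\subset(\mathbb R^d)^N$. Two realizations are *projectively equivalent* if the cones over them in $\mathbb R^{d+1}$ differ by a linear isomorphism that respects the labels. The polytope is *projectively unique* if all its realizations are projectively equivalent. It is *inscribed* if its vertices lie on a sphere.

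For $d\le3$, the dimension of $\mathcal R(P)$ grows with $N$ (Legendre, Steinitz), and there are only finitely many projectively unique $d$-polytopes. Perles and Shephard [PS] asked whether this finiteness holds in every dimension.

### Previous results

Adiprasito and Ziegler [AZ] proved the following two theorems.

* **(A)** For $d\ge4$ and $n\ge1$, there is a $d$-polytope $P$ with $12(n+1)+d-4$ vertices and $\dim\mathcal R(P)\le d(d+1)+76$.
* **(B)** For $d\ge69$ and $n\ge1$, there is a projectively unique $d$-polytope with $12(n+1)+d+60$ vertices.

They use spherical realizations. Their realization space is covered by open copies of ours, one for each open hemisphere, so the dimensions agree.

Using [AP], they also obtained two variants of (B) in unspecified large dimensions. In one the polytopes are inscribed. In the other they are realizable over a prescribed real number field but over no proper subfield, and the dimension depends on the field.

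Their proof builds cubical tori layer by layer, and shows by spherical geometry that the recursion never breaks down. It establishes convexity with a new Alexandrov–van Heijenoort theorem; an alternative using the Maxwell–Cremona correspondence is sketched. For (B), it then applies Lawrence extensions to a 64-point configuration. I know of no other proof and no better constants. Bogart, Gouveia and Torres [BGT] list the Perles–Shephard question as open for $4\le d\le68$.

### New results

**Theorem 1.** *For all $d\ge4$ and $N\ge d+6$, there is a $d$-polytope $P$ with $N$ vertices and $\dim\mathcal R(P)\le d(d+1)+10$. For $d=4$ this bound is $30$.*

**Theorem 2.** *For every $d\ge7$, there are infinitely many projectively unique $d$-polytopes. More precisely, there is an inscribed projectively unique $d$-polytope with $N$ vertices if $d\ge7$ and $N-d\ge9$ is odd, and also if $d\ge8$ and $N-d\ge12$ is even.*

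**Theorem 3.** *Let $F\subset\mathbb R$ be a finite extension of $\mathbb Q$, and let $d\ge9$. For all sufficiently large $N$ with $N-d$ odd, there is a projectively unique $d$-polytope with $N$ vertices that is realizable over $F$ but over no proper subfield.*

Theorems 1 and 2 contain (A) and (B), including the vertex counts. Their proofs, in Sections 2 and 3, are independent of each other. They use only linear algebra, basic facts about faces of polytopes, and a parameter count. Every face we need is exposed by an explicit functional, so no local-to-global convexity argument arises. Section 4 is needed only for Theorem 3. Dimensions 4, 5 and 6 of the Perles–Shephard question are not settled here.

**Credits.** The strategy of letting boundedly many vertices determine all the others is from [AZ]. Extra vertices that pass information from one polygonal face to another appear in the Lawrence extensions and "transmitters" of Richter-Gebert [RG]. Our main idea is to link the *same* two polygons twice, with the second link shifted by one vertex. We also use the standard Cayley embedding; see [HRS].

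## 2. Proof of Theorem 1

Use coordinates $x_0,\dots,x_4$ on $\mathbb R^5$, and let $\tau$ exchange $(x_1,x_2)$ with $(x_3,x_4)$. Fix $n\ge6$ and put
$$z_k=\tau^k(1,\,2^k,\,2^{-k},\,0,\,0)\qquad(0\le k<n),$$
$$u=(0,-1,2,2,-1),\qquad u'=(0,-2,2,4,-1),\qquad w=\tau u,\qquad w'=\tau u'.$$
The functional $x_1+x_2+x_3+x_4$ is positive on these $n+4$ vectors, so they generate the cone over a polytope $P$. We name each face by the generators it contains. Put
$$A=\{z_k:k\text{ even}\},\qquad B=\{z_k:k\text{ odd}\}.$$

**Two polygons.** The following functionals are nonnegative on all generators.

| | $A$ | $B$ | $u$ | $u'$ | $w$ | $w'$ |
|---|---|---|---|---|---|---|
| $x_3+2x_4$ | 0 | + | 0 | 2 | 3 | 2 |
| $x_3+x_4$ | 0 | + | 1 | 3 | 1 | 0 |
| $x_1+2x_2$ | + | 0 | 3 | 2 | 0 | 2 |
| $x_1+x_2$ | + | 0 | 1 | 0 | 1 | 3 |

Hence $A\cup\{u\}$, $A\cup\{w'\}$, $B\cup\{w\}$ and $B\cup\{u'\}$ are faces. Taking intersections shows that $A$ and $B$ are faces too.

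**A chain of quadrilaterals.** Let $\lambda=x_1+\frac12x_3$ and $\mu=x_2+2x_4$. Both vanish on $u,u'$ and are positive on $w,w'$. For $0\le m\le n-2$, put
$$f_m=(2^{-m}\lambda+2^m\mu-2x_0)\circ\tau^m .$$
Write $c(s)=2^s+2^{-s}-2$, which vanishes at $s=0$ and is positive elsewhere. Then
$$f_m(z_k)=\begin{cases}c(k-m)&\text{if }k\equiv m\pmod 2,\\ c(k-m-1)&\text{otherwise.}\end{cases}$$
So $f_m$ is nonnegative on all generators, and it exposes the face
$$K_m=\begin{cases}\{z_m,z_{m+1},u,u'\}&\text{if $m$ is even},\\ \{z_m,z_{m+1},w,w'\}&\text{if $m$ is odd}.\end{cases}$$

Every generator is a vertex, because it is an intersection of the faces found so far. For example, $\{z_0\}=K_0\cap A$ and $\{u\}=K_0\cap K_2\cap(A\cup\{u\})$.

For even $m$, the vector $z_{m+1}-z_m$ lies in the plane $x_0=\lambda=\mu=0$, which is spanned by $u,u'$. For odd $m$, it lies in the span of $w,w'$ by the same computation. Thus each $K_m$ is a quadrilateral.

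The sets $A$ and $B$ have at least three elements each and lie in 3-dimensional coordinate subspaces, so they are polygons. It follows that the four proper faces in the table have dimension 3, and that $\dim P=4$.

**Ten vertices determine the rest.** Consider any realization of $P$. The plane of $A$ and the line $ww'$ together span a 4-dimensional affine space, because $A\cup\{w'\}$ is a 3-face that does not contain $w$. So for odd $m$, the plane of $K_m$ meets the plane of $A$ in exactly one point, their common vertex $z_{m+1}$. For even $m$, the same argument applies to $B$ and the line $uu'$. Therefore
$$\{z_{m+1}\}=\begin{cases}\operatorname{aff}(u,u',z_m)\cap\operatorname{aff}(z_1,z_3,z_5)&\text{if $m$ is even},\\ \operatorname{aff}(w,w',z_m)\cap\operatorname{aff}(z_0,z_2,z_4)&\text{if $m$ is odd}.\end{cases}$$
By induction, the realization is determined by $u,u',w,w',z_0,\dots,z_5$.

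Now take the $(d-4)$-fold pyramid over $P$. It is a $d$-polytope with $n+d$ vertices, and each of its realizations is determined by these ten vertices and the $d-4$ apexes. The apexes and $u,u',w,w',z_0$ are $d+1$ points of $\mathbb R^d$. Each of $z_1,\dots,z_5$ lies in a plane spanned by three earlier points, so it contributes at most two parameters. The realization space therefore has dimension at most $d(d+1)+10$. ∎

*Remark.* Joins can be avoided. The polytope $P$ is not a join: every 4-dimensional join is a pyramid, whereas every vertex of $P$ lies in a quadrilateral face. For $d\ge5$, replace the last pyramid by a bipyramid, which is never a join. All proper faces of $P$ survive, and the same count gives the bound $d(d+2)+10$.

## 3. Proof of Theorem 2

We start with the join of two polygons. We then add tetrahedra, each of which forces a chosen matching between the two polygons to be an affine map.

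### 3.1 Cayley polytopes

For a polytope $Q$ and an affine function $f$, let $Q^f$ denote the face of $Q$ on which $f$ is minimal.

Let $k\ge1$, and let $Q_0,\dots,Q_k\subset\mathbb R^5$ be polytopes with $\dim Q_0=5$. Their *Cayley polytope* is
$$C=\operatorname{conv}\bigcup_{j=0}^k\,(Q_j\times\{e_j\})\subset\mathbb R^5\times\mathbb R^{k+1}.$$
It has dimension $5+k$, and its vertices are those of the $Q_j\times\{e_j\}$.

A linear functional restricts to $Q_j\times\{e_j\}$ as $f+c_j$, with a common $f$ and arbitrary constants $c_j$. So the nonempty faces of $C$ are exactly the sets
$$\operatorname{conv}\bigcup_{j\in I}(Q_j^f\times\{e_j\}),\qquad \emptyset\ne I\subseteq\{0,\dots,k\}.\tag{1}$$
The face (1) has dimension $|I|-1+\dim\sum_{j\in I}Q_j^f$, where the sum is a Minkowski sum.

The projective class of $C$ does not change if we apply one affine bijection to all the $Q_j$. Nor does it change if we translate or positively scale a single $Q_j$.

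**Lemma 4.** *Every realization of $C$ is projectively equivalent to the Cayley polytope of some $Q'_0,\dots,Q'_k\subset\mathbb R^5$, where $Q'_j$ has the same labelled face lattice as $Q_j$. Moreover, for every $f$ there is an $f'$ such that, for all $j$, the face $(Q'_j)^{f'}$ corresponds to $Q_j^f$ and*
$$\dim\big((Q'_0)^{f'}+(Q'_j)^{f'}\big)=\dim\big(Q_0^f+Q_j^f\big).$$

*Proof.* The vertices not coming from $Q_j$ form a face. So on the cone over the realization there is a linear functional $h_j$ that vanishes on those vertices and is positive on the vertices coming from $Q_j$. Rescale the latter so that $h_j=1$ on them.

The functionals $h_0,\dots,h_k$ are linearly independent. Taking them as the last $k+1$ coordinates exhibits a Cayley polytope. The remaining claims follow from (1), applied with $I=\{0,\dots,k\}$ and with $I=\{0,j\}$, because corresponding faces have equal dimensions. ∎

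### 3.2 From rigid polygons to projectively unique polytopes

Let $\Gamma\subset\mathbb R^2$ be the unit circle or a parabola, and let $X\subset\Gamma$ be finite. Let $T_1=\mathrm{id},T_2,\dots,T_k$ be affine bijections of $\mathbb R^2$ with $T_j\Gamma=\Gamma$. Assume that each set $X_j=X\cap T_j^{-1}X$ has at least four points.

Consider realizations $p:X\to\mathbb R^2$ of the polygon $\operatorname{conv}X$ for which there are affine maps $T'_j$ with
$$p(T_jx)=T'_j\,p(x)\qquad\text{for all $j$ and all }x\in X_j.$$
Call $(X;T_1,\dots,T_k)$ *rigid* if every such $p$ is the restriction of an affine map.

**Proposition 5.** *If $(X;T_1,\dots,T_k)$ is rigid, then there is a projectively unique polytope of dimension $5+k$ with $2|X|+4k$ vertices that has $\operatorname{conv}X$ as a face. It is realizable over any field over which $X$ and the $T_j$ are defined. If $\Gamma$ is the circle, it has an inscribed realization.*

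*Proof.* **Step 1: the join.** Write $\mathbb R^5=\mathbb R^2\times\mathbb R^2\times\mathbb R$, and put
$$a(x)=(x,0,0),\qquad b(x)=(0,x,1),\qquad Q_0=\operatorname{conv}\big(a(X)\cup b(X)\big).$$
For affine functions $g,h$ on $\mathbb R^2$, let $[g,h]$ be the unique affine function $f$ on $\mathbb R^5$ with $f\circ a=g$ and $f\circ b=h$.

An *edge function* of a polygon is an affine function that vanishes on one edge and is positive on the rest of the polygon. If $g$ is an edge function of $\operatorname{conv}X$, then $[g,0]$ and $[0,g]$ expose facets of $Q_0$.

For an affine map $T$ of $\mathbb R^2$, let $E(T)$ be the linear span of the vectors
$$b(Tx)-a(x)=(-x,Tx,1),\qquad x\in\mathbb R^2.$$
Any three non-collinear points $x$ give a basis of $E(T)$, and
$$b(y)-a(x)\in E(T)\iff y=Tx.\tag{2}$$

**Step 2: the tetrahedra.** For each $j\ge1$ we construct a tetrahedron $Q_j\subset E(T_j)$ whose facets are exposed by functions that also expose facets of $Q_0$. Write $T=T_j$.

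Take four points $y_1,\dots,y_4\in X_j$ in counterclockwise order. Consider the edge leaving $y_i$ counterclockwise in $\operatorname{conv}X$ if $i$ is odd, and in $\operatorname{conv}T^{-1}X$ if $i$ is even. Let $g_i$ be its edge function. (For Theorem 2 we will have $TX=X$, so these are simply four edges of one polygon.)

Each chosen edge ends no later than the next one starts. So all four are edges, in this cyclic order, of the convex hull of their endpoints. Hence the $g_i$ span four extreme rays, in cyclic order, of the 3-dimensional cone of affine functions that are nonnegative on this hull. Consequently any three of them are linearly independent, and
$$c_1g_1+c_3g_3=c_2g_2+c_4g_4\qquad\text{for some }c_i>0.$$

Put $f_i=[g_i,0]$ for odd $i$ and $f_i=[0,g_i\circ T^{-1}]$ for even $i$. Each $f_i$ exposes a facet of $Q_0$, and its linear part $\ell_i$ satisfies
$$\ell_i\big(b(Tx)-a(x)\big)=(-1)^ig_i(x).$$
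Thus on $E(T)$, any three of the $\ell_i$ are independent and $\sum c_i\ell_i=0$. It follows that
$$Q_j=\{v\in E(T):\ \ell_i(v)\ge-1\text{ for }i=1,\dots,4\}$$
is a tetrahedron with facets $Q_j^{f_i}$.

Let $C$ be the Cayley polytope of $Q_0,\dots,Q_k$. It has the stated dimension, number of vertices and polygonal face.

**Step 3: the join is unique.** Take a realization of $C$, and let $Q'_0,\dots,Q'_k$ be as in Lemma 4. Fix three points $x_1,x_2,x_3\in X$. The faces of $Q'_0$ labelled $a(X)$ and $b(X)$ are polygons that together span $\mathbb R^5$. So after an affine bijection, the six vertices labelled $a(x_i)$ and $b(x_i)$ are in their original positions. The vertices of $Q'_0$ are then $a(p(x))$ and $b(q(x))$, where $p$ and $q$ are realizations of $\operatorname{conv}X$ that fix $x_1,x_2,x_3$.

Let $j\ge1$ and $x\in X_j$. The tangent to $\Gamma$ at $x$ gives an affine function $g$ that vanishes at $x$ and is positive on the rest of $\Gamma$. The function $f=[g,g\circ T_j^{-1}]$ exposes the edge of $Q_0$ from $a(x)$ to $b(T_jx)$, which is parallel to $E(T_j)$. It is also constant on $E(T_j)$. Hence
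$$Q_j^f=Q_j\qquad\text{and}\qquad\dim(Q_0^f+Q_j^f)=3.$$
By Lemma 4, the corresponding edge of $Q'_0$ is parallel to $Q'_j$. That is, if $E'_j$ is the 3-dimensional linear space parallel to $Q'_j$, then
$$b(q(T_jx))-a(p(x))\in E'_j\qquad\text{for all }x\in X_j.$$

Let $T'_j$ be the affine map that sends $p(x)$ to $q(T_jx)$ for three chosen points $x\in X_j$. Then $E'_j$ contains a basis of $E(T'_j)$, so $E'_j=E(T'_j)$. Now (2) gives
$$q(T_jx)=T'_j\,p(x)\qquad\text{for all }x\in X_j.$$
For $j=1$, this shows that $T'_1$ fixes $x_1,x_2,x_3$. So $T'_1=\mathrm{id}$ and $q=p$. By rigidity, $p$ is affine, and hence it is the identity. Therefore $Q'_0=Q_0$, $T'_j=T_j$ and $E'_j=E(T_j)$.

**Step 4: the tetrahedra are unique.** Fix $j\ge1$, and apply Lemma 4 to the functions $f_1,\dots,f_4$ of Step 2. Since $f'_i$ and $f_i$ expose the same facet of $Q'_0=Q_0$, their linear parts are positive multiples of each other. So $Q'_j$ and $Q_j$ are parallel tetrahedra with the same inner normals at corresponding facets. They therefore differ by a translation and a positive scaling. This proves that $C$ is projectively unique.

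Finally, Steps 1 and 2 can be carried out over any field over which $X$ and the $T_j$ are defined. If $\Gamma$ is the circle, then $Q_0$ is inscribed in a sphere centred at $(0,0,\frac12)$, and every tetrahedron is inscribed. Translate and scale each $Q_j$ so that its vertices are unit vectors. Then all vertices of the Cayley polytope have norm $\sqrt2$. ∎

### 3.3 Regular polygons

Let $X$ be the vertex set of a regular $n$-gon on the unit circle, where $n\ge4$. Let $T$ be the rotation by $2\pi/n$.

Then $(X;\mathrm{id},T)$ is rigid. Indeed, suppose that $p(Tx)=T'p(x)$ for all $x\in X$. The affine map $T'$ has order $n$ and fixes the centroid of $p(X)$. Averaging an inner product over the powers of $T'$ makes it an isometry. In this metric, the convex polygon $p(X)$ is inscribed in a circle and has equal sides. So it is regular, and $p$ is affine.

Proposition 5 now gives an inscribed projectively unique 7-polytope with $2n+8$ vertices. Applied to $(X;\mathrm{id},T,T)$, it gives one of dimension 8 with $2n+12$ vertices.

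Taking a pyramid raises both the dimension and the number of vertices by one, and preserves being inscribed. It also preserves projective uniqueness, because the cone over a pyramid is the direct sum of a ray and the cone over the base. Theorem 2 follows. ∎

## 4. Proof of Theorem 3

We apply Proposition 5 to the parabola $\gamma(t)=(t,t^2)$, and label its points by the parameter $t$. The affine maps
$$S(x,y)=(x+1,\,y+2x+1),\qquad M_c(x,y)=(cx,\,c^2y)$$
act on the parabola by $t\mapsto t+1$ and $t\mapsto ct$. As in the von Staudt constructions of [AP], we encode a minimal polynomial and use the order of the points to select one of its roots.

**The polygon.** If $F=\mathbb Q$, put $\theta=2$ and $X=\{0,\dots,n\}$ with $n\ge8$.

Otherwise, write $F=\mathbb Q(\theta)$ with $\theta$ a positive algebraic integer. After multiplying $\theta$ by a large integer, we may assume that it is the only root of its minimal polynomial $\varphi$ in some interval $(m,m+1)$, where $m\ge0$ is an integer. Horner's rule gives a sequence
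$$1=t_0,\ t_1,\ \dots,\ t_r=\varphi(\theta)=0$$
in which each step adds $\pm1$ or multiplies by $\theta$. The same steps, with any $\alpha$ in place of $\theta$, produce $\varphi(\alpha)$. For $n\ge\max(8,m+1)$, put
$$X=\{0,\dots,n\}\cup\{t_0,\dots,t_r\}\cup\{\theta,\ 2\theta,\ 4\theta,\ \theta+1,\ \theta^{-1},\ \theta^{-1}+1\}.$$

We claim that $(X;\mathrm{id},S,M_2,M_\theta)$ is rigid in both cases. Each $X_j$ contains $0,1,2,4$. Let $p$ be as in the definition of rigidity, with affine maps $S',D',M'$ corresponding to $S,M_2,M_\theta$. These maps are invertible, since their images contain three non-collinear points.

**The integers.** Both $D'S'$ and $S'^2D'$ send $p(i)$ to $p(2i+2)$ for $i=0,1,2$, so they are equal. Hence the linear part $L$ of $S'$ is conjugate to $L^2$, and squaring permutes its two nonzero eigenvalues. These are therefore either $1,1$ or the two primitive cube roots of unity.

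In the second case $S'$ has a fixed point and $S'^3=\mathrm{id}$, which contradicts $p(3)\ne p(0)$. So $(L-I)^2=0$, and
$$p(i+1)-p(i)=L^i\big(p(1)-p(0)\big)$$
is an affine function of $i$. Thus $p(i)$ is quadratic in $i$. After an affine change of coordinates, $p(i)=\gamma(i)$ for $0\le i\le n$. Then $S'=S$ and $D'=M_2$. This proves rigidity when $F=\mathbb Q$.

**The other points.** The map $M'$ fixes the origin $\gamma(0)$. It commutes with $M_2$ on the basis $\gamma(1),\gamma(2)$, because both compositions send $\gamma(i)$ to $p(2i\theta)$. Hence $M'=\operatorname{diag}(\alpha,\beta)$ for some nonzero $\alpha,\beta$.

The identity $\theta+1=\theta(\theta^{-1}+1)$ gives two expressions for $p(\theta+1)$:
$$SM'\gamma(1)=M'SM'^{-1}\gamma(1).$$
Comparing second coordinates gives $\beta+2\alpha+1=1+2\beta/\alpha+\beta$. So $\beta=\alpha^2$, that is, $M'=M_\alpha$.

Following the sequence $t_0,\dots,t_r$ now gives $p(0)=\gamma(\varphi(\alpha))$, so $\varphi(\alpha)=0$. Also $p(\theta)=\gamma(\alpha)$, so the cyclic order of the vertices forces $m<\alpha<m+1$. Hence $\alpha=\theta$.

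Every point of $X$ is reached from an integer by applying $S^{\pm1}$ and $M_\theta^{\pm1}$ within $X$. So $p=\gamma$ on $X$, which proves rigidity.

**Conclusion.** Proposition 5 gives a projectively unique 9-polytope over $F$ with $2|X|+16$ vertices. As $n$ grows, $|X|$ takes every sufficiently large value. Pyramids give all dimensions $d\ge9$.

Every realization of these polytopes has a face projectively equivalent to $\operatorname{conv}X$. If $F\ne\mathbb Q$, consider the lines from $\gamma(3)$ to $\gamma(0),\gamma(1),\gamma(2),\gamma(\theta)$. Their slopes are $3,4,5,3+\theta$, so their cross-ratio generates $F$. This cross-ratio is a projective invariant, and it lies in any field that contains the coordinates of a realization. So no proper subfield of $F$ suffices. ∎

## References

[AP] K. A. Adiprasito and A. Padrol, *A universality theorem for projectively unique polytopes and a conjecture of Shephard*, Israel J. Math. 211 (2016), 239–255. arXiv:1301.2960.

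[AZ] K. A. Adiprasito and G. M. Ziegler, *Many projectively unique polytopes*, Invent. Math. 199 (2015), 581–652. arXiv:1212.5812.

[BGT] T. Bogart, J. Gouveia and J. C. Torres, *An algebraic approach to projective uniqueness with an application to order polytopes*, arXiv:2005.00640.

[HRS] B. Huber, J. Rambau and F. Santos, *The Cayley trick, lifting subdivisions and the Bohne–Dress theorem on zonotopal tilings*, J. Eur. Math. Soc. 2 (2000), 179–198.

[PS] M. A. Perles and G. C. Shephard, *A construction for projectively unique polytopes*, Geom. Dedicata 3 (1974), 357–363.

[RG] J. Richter-Gebert, *Realization Spaces of Polytopes*, Lecture Notes in Mathematics 1643, Springer, 1996.
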